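\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[The Neumann problem in Heisenberg groups]{The Neumann problem on intrinsic Lipschitz domains \\ in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

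\begin{abstract}
Jerison and Kenig proved that the Neumann problem for the Laplacian is solvable in $L^{2}$ on every Lipschitz domain in $\R^{d}$. We show that their theorem fails for the sub-Laplacian in every Heisenberg group $\He^{n}$, and that no change of exponent repairs it. There is an intrinsic Lipschitz domain, and a smooth compactly supported Neumann datum, for which the non-tangential maximal function of the horizontal gradient of the solution is not locally integrable. In $\He^{1}$, the Lipschitz constant can be arbitrarily small.

In the positive direction, we prove that for $n \geq 2$ the $L^{2}$ Neumann problem is solvable on all intrinsic Lipschitz domains with a sufficiently small constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topic of this paper is the Neumann problem for the sub-Laplacian $\Delta$ on rough domains in the Heisenberg group $\He^{n} = \R^{2n} \times \R$. The notation is explained in Section \ref{s:prelim}. Fix a unit vector $e \in \R^{2n}$, and let $\W := e^{\perp} \times \R$. Every point of $\He^{n}$ can be written uniquely as $q \cdot se$ with $q \in \W$ and $s \in \R$.

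\begin{definition}
Let $\varphi \colon \W \to \R$ be continuous. The set $\Omega = \{q \cdot se : s > \varphi(q)\}$ is an \emph{intrinsic $L$-Lipschitz domain} if $|s| \leq L\|q\|$ whenever $q \cdot se = p^{-1} \cdot p'$ for some $p,p' \in \partial\Omega$.
\end{definition}

The boundaries of these domains are the intrinsic Lipschitz graphs of Franchi, Serapioni, and Serra Cassano, see \cite{FS}. We identify $\partial\Omega$ with $\W$ through the graph map $\Phi(q) := q \cdot \varphi(q)e$. Lebesgue measure $dq$ then becomes a measure $\mu$ on $\partial\Omega$, comparable to $\mathcal{H}^{2n+1}|_{\partial\Omega}$.

In $\R^{d}$, the theory is classical. Fabes, Jodeit, and Rivi\`ere \cite{FJR} solved the Neumann problem on $C^{1}$ domains in 1978, using layer potentials. In 1981, Jerison and Kenig \cite{JK} proved the estimate
\begin{equation}\label{JK} \|(\nabla u)^{\ast}\|_{L^{2}(\partial\Omega)} \lesssim \|\partial_{\nu}u\|_{L^{2}(\partial\Omega)} \end{equation}
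for harmonic functions on arbitrary Lipschitz domains. Here $(\nabla u)^{\ast}$ is the non-tangential maximal function of the gradient. Verchota \cite{V} represented the solutions by layer potentials, and Dahlberg and Kenig \cite{DK} extended \eqref{JK} to $1 < p < 2 + \epsilon$. None of the last three results restricts the size of the Lipschitz constant.

\subsection{The Neumann problem in $\He^{n}$} How much of this survives in Heisenberg groups? Jerison \cite{J1} studied the Dirichlet problem on smooth domains, and Nhieu \cite{Nh} developed the variational theory of the Neumann problem. The prospect of boundary estimates on non-smooth domains was one motivation for the work of F\"assler and Orponen \cite{FO} on singular integrals. They proved that horizontally odd kernels give bounded operators on \emph{Lipschitz flags} in $\He^{1}$, which are the intrinsic Lipschitz graphs invariant under vertical translations. Orponen and Villa \cite{OV} used this to solve the $L^{2}$ Dirichlet and Neumann problems on domains bounded by flags, with any Lipschitz constant. Chousionis, Li, and Young \cite{CLY2} later found an intrinsic Lipschitz graph in $\He^{1}$ on which the Riesz transform is unbounded. This obstructs the method of layer potentials in $\He^{1}$, but it does not decide the boundary value problem. For $n \geq 2$ the evidence pointed the other way, since the same authors \cite{CLY1} showed that intrinsic Lipschitz graphs then satisfy the Euclidean form of the strong geometric lemma.

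We use the usual notion of solvability, as in \cite{KP}. From now on, $\nabla$ is the horizontal gradient.

\begin{definition}\label{d:solution}
Let $\Omega$ be an intrinsic Lipschitz domain, and let $\mathcal{E}(\Omega) := \{u \in L^{2}_{\mathrm{loc}}(\Omega) : \nabla u \in L^{2}(\Omega)\}$. A \emph{datum} is a bounded, compactly supported function $g$ on $\partial\Omega$ with $\int g \, d\mu = 0$. The \emph{solution} with datum $g$ is the function $u \in \mathcal{E}(\Omega)$, unique up to a constant, such that
\begin{equation}\label{weak} \int_{\Omega} \ip{\nabla u}{\nabla \phi} = \int_{\partial\Omega} g\phi \, d\mu, \qquad \phi \in \mathcal{E}(\Omega). \end{equation}
The \emph{$L^{p}$ Neumann problem is solvable} if $\|(\nabla u)^{\ast}\|_{L^{p}(\mu)} \leq C\|g\|_{L^{p}(\mu)}$ for all data $g$.
\end{definition}

Here $h^{\ast}(p) := \sup\{|h(p')| : p' \in \Omega, \ d(p,p') \leq A\dist(p',\partial\Omega)\}$. The aperture $A$ is fixed so large that this region contains the ray $\{p \cdot se : s > 0\}$. Our main result says that the Euclidean theory breaks down at every exponent.

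\begin{thm}\label{t:main}
Let $n \geq 1$ and $\alpha \in (0,1]$. There exist an intrinsic Lipschitz domain $\Omega \subset \He^{n}$, with $\varphi$ compactly supported, and a smooth datum $g$ supported away from $\spt \varphi$, such that the solution satisfies
\[ (\nabla u)^{\ast} \notin L^{\alpha}_{\mathrm{loc}}(\mu). \]
In particular, the $L^{p}$ Neumann problem on $\Omega$ is not solvable for any $p \in [1,\infty]$. If $n = 1$, the Lipschitz constant of $\Omega$ can be taken arbitrarily small.
\end{thm}

Taking $\alpha < 1$ also excludes Hardy space and weak type estimates. The failure is already visible on smooth domains. The proof gives functions $\varphi_{k} \in C^{\infty}_{c}(\W)$, with uniformly bounded supports and intrinsic Lipschitz constants, whose classical solutions with the fixed datum $g$ satisfy $\int_{U} |\nabla u_{k}|^{\alpha} \, d\mu \to \infty$ on a fixed bounded set $U$. So neither layer potentials nor any other method can give a version of \eqref{JK} whose constant depends only on the Lipschitz constant.

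\subsection{Small Lipschitz constants} The last sentence of Theorem \ref{t:main} is special to $\He^{1}$.

\begin{thm}\label{t:small}
For every $n \geq 2$ there exists $L_{n} > 0$ such that the $L^{2}$ Neumann problem is solvable on every intrinsic $L_{n}$-Lipschitz domain $\Omega \subset \He^{n}$. More precisely,
\[ \int_{\partial\Omega} [(\nabla u)^{\ast}]^{2} \, d\mu + \int_{\Omega} \dist(\cdot,\partial\Omega)|\nabla^{2}u|^{2} \lesssim_{n,A} \int_{\partial\Omega} g^{2} \, d\mu. \]
\end{thm}

Thus \eqref{JK} holds for all Lipschitz constants in no Heisenberg group, and it holds for all small Lipschitz constants exactly when $n \geq 2$. We prove the positive result only for $p = 2$, and we do not treat the Dirichlet problem. The following question also remains.

\begin{question} Does the conclusion of Theorem \ref{t:main}, apart from its last sentence, hold in every non-abelian Carnot group? \end{question}

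\subsection{The proof in $\R^{d}$} The estimate \eqref{JK} rests on the Rellich identity: for harmonic $u$, the field $|\nabla u|^{2}e - 2(\partial_{e}u)\nabla u$ has no divergence. Think of $v = \nabla u$ as the velocity of an ideal fluid flowing along $\partial\Omega$. The identity says that a bump placed on the boundary feels no drag, which is d'Alembert's paradox. It also says that adding bumps to a graph cannot increase $\int |v|^{2} \, dq$. In $\He^{n}$, the corresponding formula is
\[ \operatorname{div}\big(|\nabla u|^{2}e - 2(X_{e}u)\nabla u\big) = 2(X_{Je}u)(Tu), \]
where $T$ is the vertical derivative. The right hand side has no sign, and we will see that bumps do feel a drag.

\subsection{The proofs: an outline} For $n \geq 2$, we prove Theorem \ref{t:main} by alternating two operations on a smooth graph. The first is a \emph{ripple}, a bump of small slope $\epsilon$. It changes $v$ by about $\epsilon$, with mean zero, so one expects averages of $v$ to change by only $\epsilon^{2}$. We place the ripple on a part of the graph so steep that its unit normal satisfies $\ip{\nu}{e} = \epsilon$. There the ripple changes the density $\ip{\nu}{e}$ of the measure $dq$ by a definite factor, and the drag correlates this change with the change of $v$. The $dq$-average of $|v|^{\alpha}$ then grows by a factor $1 + c\epsilon$.

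The second operation is a \emph{corrugation} whose grooves follow the flow lines. It leaves $v$ almost unchanged, and it restores the normal needed for the next ripple on all but a fraction $\eta \ll \epsilon$ of the graph. That fraction becomes steeper, but it is never modified again. So the Lipschitz constant stays bounded, while $\int |v|^{\alpha} \, dq$ grows geometrically. In $\He^{1}$ there is no room for such grooves. Instead, we use long ripples whose mean effect on $v$ is much larger than the variance they add to the slope.

The iteration of small bumps to defeat an estimate for harmonic functions goes back to Wolff \cite{W}. Long bumps in $\He^{1}$ were introduced by Naor and Young \cite{NY}, and combined with a stopping time in \cite{CLY2}. Corrugations are a Euclidean device in the tradition of Nash \cite{Na}, and we claim no novelty for them.

For Theorem \ref{t:small}, we build a regularised distance from the geometric lemma of \cite{CLY1}, and integrate by parts against it. This is the scheme used by Hofmann and Lewis \cite{HL} for the heat equation, where smallness is also needed, and by Dindo\v{s}, Pipher, and Rule \cite{DPR} for elliptic equations. In our setting the commutator terms are not small even on a half-space. They are absorbed by a separate inequality, which requires $n \geq 2$.

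Section \ref{s:prelim} contains preliminaries. The two operations are described in Section \ref{s:modify}, and the drag is computed in Section \ref{s:drag}. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorem \ref{t:small} in Section \ref{s:small}.

\section{Preliminaries}\label{s:prelim}

\subsection{The Heisenberg group} Let $J$ be multiplication by $i$ on $\R^{2n} = \C^{n}$, and let $\omega(z,z') := \ip{Jz}{z'}$. The group law is
\[ (z,t) \cdot (z',t') = (z + z', t + t' + \tfrac{1}{2}\omega(z,z')), \]
and $a \in \R^{2n}$ is identified with $(a,0)$. We use the norm $\|(z,t)\| = (|z|^{4} + 16t^{2})^{1/4}$, the metric $d(p,p') = \|p^{-1} \cdot p'\|$, and the dilations $\delta_{r}(z,t) = (rz,r^{2}t)$. We write $Q := 2n + 2$. The left-invariant fields $X_{a} := \partial_{a} + \tfrac{1}{2}\omega(z,a)\partial_{t}$ and $T := \partial_{t}$ satisfy $[X_{a},X_{b}] = \omega(a,b)T$. Fix an orthonormal basis $e_{0},\ldots,e_{2n-1}$ with $e_{0} = e$ and $e_{2j+1} = Je_{2j}$, and set
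\[ X_{j} := X_{e_{j}}, \qquad \nabla u := \sum_{j} (X_{j}u)e_{j}, \qquad \Delta := \sum_{j} X_{j}^{2}. \]
The symbol $\nabla^{k}u$ stands for all horizontal derivatives of order exactly $k$. Unitary maps of $\C^{n}$ act as isometric automorphisms preserving $\Delta$. The function $\ell_{a}(z,t) := \ip{z}{a}$ has $\nabla \ell_{a} = a$, and functions $\ell_{a} + c$ are called \emph{affine}. If $\Delta u = 0$ in $B(p,r)$, then
\begin{equation}\label{interior} \sup_{B(p,r/2)} |\nabla^{k}u| \lesssim_{k} r^{m-k}\fint_{B(p,r)} |\nabla^{m}u|, \qquad m \in \{1,2\}, \ k \geq m. \end{equation}
This follows from hypoellipticity and the Poincar\'e inequality \cite{J2}, after subtracting an affine function.

\subsection{Intrinsic Lipschitz domains} On an intrinsic $L$-Lipschitz domain, $\mu$ is $(Q-1)$-regular, and $\dist(p \cdot se,\partial\Omega) \sim_{L} s$ for $p \in \partial\Omega$ and $s > 0$, see \cite{FS}. The sets $p \cdot \R e$ are called \emph{$e$-lines}. Functions on $\W$ are extended to be constant on $e$-lines.

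Suppose that $\varphi$ is smooth. The defining function $b(q \cdot se) := s - \varphi(q)$ has $X_{e}b = 1$. On $\partial\Omega$ we put
\[ N := \nabla b, \qquad \nu := N/|N|, \qquad d\sigma := |N| \, d\mu. \]
Then $\ip{N}{e} = 1$ and $d\mu = \ip{\nu}{e} \, d\sigma$. For smooth compactly supported $h$,
\begin{equation}\label{div} \int_{\Omega} \nabla h = -\int_{\partial\Omega} h\nu \, d\sigma, \qquad \int_{\Omega} Th = \int_{\W} (h \circ \Phi) \, T\varphi \, dq. \end{equation}

\begin{lemma}\label{l:cone} If $\varphi$ is smooth and $|N - e| \leq S$, then $\Omega$ is an intrinsic $L$-Lipschitz domain with $L \lesssim \max\{S,\sqrt{S}\}$. \end{lemma}

\begin{proof} If $a \perp e$ and $|a| < 1/S$, then $X_{e+a}$ points strictly into $\Omega$ along $\partial\Omega$. Hence $\overline{\Omega} \cdot s(e + a) \subset \Omega$ for $s > 0$. For $z \perp e$ and $\lambda \in \R$,
\[ (e + z/2 - \lambda Je) \cdot (e + z/2 + \lambda Je) = (2e + z,\lambda). \]
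By dilation, every $q \cdot se$ with $s > C\max\{S,\sqrt{S}\}\|q\|$ is a product of two vectors of the form $\tfrac{s}{2}(e + a)$, with $a$ as above. So $\overline{\Omega} \cdot q \cdot se \subset \Omega$. The case $s < 0$ is symmetric. \end{proof}

Functions in $\mathcal{E}(\Omega)$ have boundary values along almost every $e$-line, and these are the values used in \eqref{weak}. The next lemma shows that the right hand side of \eqref{weak} is bounded by $C\|\nabla\phi\|_{2}$. Solutions therefore exist, by the Riesz representation theorem.

\begin{lemma}\label{l:poincare} Let $\Omega$ be an intrinsic $L$-Lipschitz domain, let $B = B(p,R)$ with $p \in \partial\Omega$, and let $u \in \mathcal{E}(\Omega)$. There are $C = C(L)$ and $c \in \R$ such that
\begin{align}
\label{trace} \frac{1}{R}\int_{\Omega \cap B} |u - c|^{2} + \int_{\partial\Omega \cap B} |u - c|^{2} \, d\mu & \leq CR\int_{\Omega \cap CB} |\nabla u|^{2},\\
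\label{weighted} \int_{\Omega \cap B} |u - c| & \leq C\int_{\Omega \cap CB} \dist(\cdot,\partial\Omega)|\nabla u|.
\end{align} \end{lemma}

\begin{proof} If $\Lambda \geq 1$ and $s \in [\Lambda R,(\Lambda + 1)R]$, then $B \cdot se \subset B' := B(p \cdot \Lambda Re,10\sqrt{\Lambda}R)$. Take $\Lambda = \Lambda(L)$ so large that a large multiple of $B'$ lies in $\Omega$, and let $c$ be the mean of $u$ over $B'$. For $p' \in \overline{\Omega} \cap B$,
\[ |u(p') - c| \leq \int_{0}^{s} |X_{e}u(p' \cdot s'e)| \, ds' + |u(p' \cdot se) - c|. \]
Average over $s$, integrate over $p'$, and use the Poincar\'e inequality on $B'$. For \eqref{weighted}, note that the part of an $e$-line in $\Omega$ lying below a given point has length comparable to the distance of that point from $\partial\Omega$. \end{proof}

Both proofs are local, and $e$ can be replaced by any unit vector. So, if the normal of a smooth domain stays within $1/2$ of a fixed unit vector in $CB$, then \eqref{trace} holds with $\sigma$ in place of $\mu$, and with constants depending only on $n$.

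\subsection{Boundary regularity} We use the following case of the local regularity theorem of Kohn and Nirenberg \cite{KN}.

\begin{proposition}\label{p:KN} Let $b$ be smooth on $B(0,1)$, with $b(0) = 0$ and $|\nabla b| \geq 1/2$. Let $E$, with $\nabla E \in L^{2}$, be a weak solution of $\Delta E = f$ in $\{b > 0\}$ and $\ip{\nabla E}{\nu} = h$ on $\{b = 0\}$, where $f$ and $h$ are smooth. Then $E$ is smooth up to $\{b = 0\}$. For every $j \geq 1$ there is $k = k(j,n)$ such that
\[ |\nabla^{j}E| \leq C\big(\|\nabla E\|_{L^{2}} + \|f\|_{C^{k}} + \|h\|_{C^{k}}\big) \quad \text{on } B(0,c) \cap \{b \geq 0\}, \]
where $c,C > 0$ depend only on $j$, $n$, and an upper bound for $\|b\|_{C^{k}}$. \end{proposition}

The theorem in \cite{KN} requires a non-characteristic boundary and a subelliptic estimate $\|\phi\|_{H^{\tau}} \lesssim \|\nabla\phi\|_{2} + \|\phi\|_{2}$, $\tau > 0$, up to the boundary. Its constants depend only on this estimate and on finitely many derivatives of the coefficients. Here the estimate holds uniformly for any $\tau < 1/2$. Indeed, take $e$ parallel to $\nabla b(0)$. By the proof of Lemma \ref{l:cone}, two points $p$ and $p \cdot y$ of the domain near $0$ are each joined to $p \cdot C\|y\|e$ by at most two horizontal segments in the domain. These have length $\lesssim \|y\|$ and directions independent of $p$. Thus $\|\phi(\cdot \, y) - \phi\|_{2} \lesssim \|y\|\|\nabla\phi\|_{2}$ locally, and $\|y\| \lesssim |y|^{1/2}$. Finally, \eqref{trace} lets us write $\|\nabla E\|_{2}$ in place of $\|E\|_{2}$.

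\section{Two ways to modify a graph}\label{s:modify}

Fix a bounded open set $U \subset \W$ and a datum $g \in C^{\infty}_{c}(\W \setminus \overline{U})$. For $\varphi \in C_{c}^{\infty}(U)$, the solution $u$ is smooth on $\overline{\Omega}$, and we extend it smoothly to $\He^{n}$. Write $v := (\nabla u) \circ \Phi$, so that $\ip{v}{N} = 0$ on $U$. The objects associated with another function $\varphi_{r}$ carry the subscript $r$.

\begin{definition} Let $O \subset U$ be open. A \emph{fine modification of $\varphi$ in $O$} is a family $\varphi_{r} \in C^{\infty}_{c}(U)$, defined for small $r > 0$, such that $\varphi_{r} = \varphi$ outside a fixed compact set $K \subset O$, and
\[ \|\varphi_{r} - \varphi\|_{\infty} + \|\nabla(u_{r} - u)\|_{L^{2}(\Omega \cap \Omega_{r})} \to 0 \quad \text{as } r \to 0. \] \end{definition}

By Proposition \ref{p:KN}, a fine modification satisfies
\begin{equation}\label{local} v_{r} \to v \quad \text{uniformly on compact subsets of } U \setminus K. \end{equation}
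We will compare $u_{r}$ with a smooth guess $\tilde{u}$. Suppose that $(\Omega_{r},\tilde{u})$ agrees with $(\Omega,u)$ outside a compact set $Z \subset U \cdot \R e$. Then \eqref{weak} and \eqref{div} show that the error $E := u_{r} - \tilde{u}$ satisfies
\begin{equation}\label{error} \int_{\Omega_{r}} \ip{\nabla E}{\nabla\phi} = \int_{\Omega_{r} \cap Z} \phi \, \Delta\tilde{u} + \int_{\partial\Omega_{r} \cap Z} \phi \, \ip{\nabla\tilde{u}}{\nu_{r}} \, d\sigma, \qquad \phi \in \mathcal{E}(\Omega_{r}). \end{equation}

\subsection{Corrugations} The first operation turns $N$ into any other normal compatible with $v$.

\begin{lemma}\label{l:corr} Let $O \subset U$ be open with $v \neq 0$ on $O$, and let $G \colon O \to (0,\infty)$ be bounded and continuous. For each $q \in O$, let $N^{\ast}(q)$ be a vector with
\[ \ip{N^{\ast}(q)}{e} = 1, \qquad \ip{N^{\ast}(q)}{v(q)} = 0, \qquad |N^{\ast}(q) - N(q)| \leq \Lambda. \]
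Let $\eta,\delta \in (0,1/2)$. There are finitely many points $q_{j} \in O$ and a fine modification $\varphi_{r} \leq \varphi$ in $O$ with the following properties for small $r$. First, $|N_{r} - N| \leq 2\Lambda/\eta + \delta$. Second, there are open sets $O_{j} = O_{j}(r)$, with disjoint closures contained in $O$, such that $\sum_{j} G(q_{j})|O_{j}| \geq (1 - 2\eta)\int_{O} G$ and
\begin{equation}\label{corr} \varphi_{r} < \varphi, \quad |N_{r} - N^{\ast}(q_{j})| < \delta, \quad |v_{r} - v(q_{j})| < \delta|v(q_{j})| \qquad \text{on } \overline{O_{j}}. \end{equation} \end{lemma}

\begin{proof} Fix $q \in O$, and put $a := N^{\ast}(q) - N(q)$. Then $a$ is orthogonal to $e$ and to $v(q)$. The field $X_{v}$ is tangent to $\partial\Omega$ over $O$ and does not vanish, and $d\ell_{a}$ annihilates it at $\Phi(q)$. By the flow box theorem, it has a smooth first integral $\vartheta$ near $q$ with $d\vartheta(q) = d\ell_{a}$. If $a = 0$, take $\vartheta \equiv 0$. Extending $\vartheta$ along $e$-lines, we have $\ip{\nabla u}{\nabla\vartheta} = 0$ on $\partial\Omega$ and $\nabla\vartheta(\Phi(q)) = a$. On all sufficiently small closed Euclidean balls $D \subset O$ centred at $q$,
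\[ |(\nabla\vartheta) \circ \Phi - a| + |N - N(q)| < \delta\eta/4, \qquad |v - v(q)| < \delta|v(q)|/2, \qquad G < (1 + \eta/4)G(q), \]
and $d\vartheta \neq 0$ unless $a = 0$. By Vitali's theorem, there are finitely many disjoint such balls $D_{j}$, with centres $q_{j}$ and first integrals $\vartheta_{j}$, and smooth cut-offs $0 \leq \chi_{j} \leq 1$ supported in the interior of $D_{j}$, such that $\sum_{j} G(q_{j})|\{\chi_{j} = 1\}| \geq (1 - \eta/2)\int_{O} G$.

Let $H \geq 1$ be smooth and $1$-periodic, with $H' = 1$ on $[0,1 - \eta]$ and $|H'| \leq 2/\eta$. Set
\[ \varphi_{r} := \varphi - r\sum_{j} \chi_{j}H(\vartheta_{j}/r). \]
Then $N_{r} = N + \sum_{j} \chi_{j}H'(\vartheta_{j}/r)(\nabla\vartheta_{j}) \circ \Phi + O(r)$, which gives the bound for $|N_{r} - N|$. As $\vartheta_{j}/r$ equidistributes modulo $1$ when $\vartheta_{j} \not\equiv 0$, the first two conditions in \eqref{corr} hold on a subset of $D_{j}$ of measure at least $(1 - \eta)|\{\chi_{j} = 1\}| - o(1)$.

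Apply \eqref{error} with $\tilde{u} = u$. The smooth functions $\Delta u$, $\ip{\nabla u}{\nabla b}$, and $\chi_{j}\ip{\nabla u}{\nabla\vartheta_{j}}$ vanish on $\partial\Omega$ over $O$. So both $\Delta u$ on $\Omega_{r} \cap Z$ and $\ip{\nabla u}{\nu_{r}}$ on $\partial\Omega_{r} \cap Z$ are $O(r)$, and their derivatives of order $k$ are $O(r^{1-k})$. The right hand side of \eqref{error} vanishes for constant $\phi$, and the domains $\Omega_{r}$ are uniformly intrinsic Lipschitz. Taking $\phi = E - c$ and using \eqref{trace}, we get $\|\nabla E\|_{2} = O(r)$. Hence $\varphi_{r}$ is a fine modification.

After dilation by $1/r$ about any boundary point, the defining function of $\Omega_{r}$ is bounded in every $C^{k}$, uniformly in $r$. Applying Proposition \ref{p:KN} on a boundedly overlapping family of $r$-balls gives
\[ \sum_{j}\int_{D_{j}} |\nabla E|^{2} \circ \Phi_{r} \, dq \leq C(r^{-1}\|\nabla E\|_{2}^{2} + r^{2}) = O(r). \]
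So the third condition in \eqref{corr} fails only on a subset of $D_{j}$ of measure $o(1)$. The three conditions are open, and we let $O_{j}$ be a large relatively compact open subset of the part of $D_{j}$ where they hold. \end{proof}

\subsection{Ripples} Let $v_{0}$ be a unit vector, and put $\nu_{0} := -Jv_{0}$ and $P := \{\ell_{\nu_{0}} = 0\}$.

\begin{definition} A \emph{ripple with direction $v_{0}$} is a pair $(\psi,w)$ of real Schwartz functions on $\He^{n}$ such that $\Delta w = 0$ in $\{\ell_{\nu_{0}} > 0\}$ and $X_{\nu_{0}}w = X_{v_{0}}\psi$ on $P$. \end{definition}

In other words, $\ell_{v_{0}} + \epsilon w$ solves the homogeneous Neumann problem in $\{\ell_{\nu_{0}} > \epsilon\psi\}$ to first order in $\epsilon$. Fix $\chi \in C^{\infty}_{c}(B(0,1))$ equal to $1$ near $0$, and write $h_{M} := (\chi \circ \delta_{1/M})h$. Multiplying a ripple by a small constant, we always assume that $|\nabla\psi_{M}| \leq 1/4$ for all $M \geq 1$.

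Let $O \Subset U$ be non-empty and open, and assume that
\begin{equation}\label{hyp} |v - v_{0}| \leq \kappa, \qquad |\nu - \nu_{0}| \leq 3\epsilon, \qquad \ip{\nu}{e} \geq \epsilon/2 \qquad \text{on } \overline{O}. \end{equation}
Fix a compact subset of $\Phi(O)$ carrying half of its $\sigma$-measure, and let $\{p_{i}\}$ be a maximal $5Mr$-separated set in it. Write
\[ B_{i} := B(p_{i},Mr), \qquad \fn := r^{Q-1}\#\{p_{i}\}, \qquad h^{(i)}(p) := h(\delta_{1/r}(p_{i}^{-1} \cdot p)). \]
The function $b_{0}(q \cdot se) := \ip{\nu(q)}{e}(s - \varphi(q))$ has $\nabla b_{0} = \nu$ on $\partial\Omega$. We define
\begin{equation}\label{ripple} b_{r} := b_{0} - \epsilon r\sum_{i} \psi_{M}^{(i)}, \qquad \Omega_{r} := \{b_{r} > 0\}, \qquad \tilde{u} := u + \epsilon r\sum_{i} w_{M}^{(i)}. \end{equation}

\begin{lemma}\label{l:ripple} Fix a ripple. For every sufficiently large $M$ there is $\kappa = \kappa(M) \in (0,1/10)$ with the following property. If $0 < \epsilon \leq \kappa$ and \eqref{hyp} holds, then \eqref{ripple} defines a fine modification of $\varphi$ in $O$. For small $r$,
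\begin{equation}\label{count} \fn \sim M^{1-Q}\sigma(\Phi(O)), \qquad \tfrac{1}{3}\ip{\nu}{e} \leq \ip{\nu_{r}}{e} \leq 2\ip{\nu}{e}, \end{equation}
the error $E = u_{r} - \tilde{u}$ satisfies $\|\nabla E\|_{2} \to 0$ and
\begin{equation}\label{Ebound} \int_{\Phi_{r}(O)} (|\nabla E| + r|\nabla^{2}E|)^{m} \, d\sigma \lesssim M^{-1}\epsilon^{m}\fn, \qquad m \in \{1,2\}, \end{equation}
and for each fixed $h \in C_{c}^{\infty}(B(0,M))$,
\begin{equation}\label{expand} r^{-Q}\int_{\Omega_{r}} h^{(i)} = \int_{\{\ell_{\nu(p_{i})} > 0\}} h - \epsilon\int_{P} \psi_{M}h \, d\sigma + O_{M,h}(\epsilon^{2}). \end{equation}
The constants do not depend on $\varphi$, $g$, or $O$. These affect only how small $r$ has to be. \end{lemma}

\begin{proof} For small $r$, the balls $2B_{i}$ lie over a fixed compact subset of $O$. On them, $X_{e}b_{r}$ lies between $\tfrac{1}{2}\ip{\nu}{e}$ and $\tfrac{3}{2}\ip{\nu}{e}$, and $|\nabla b_{r} - \nu_{0}| \leq 4\epsilon$. So $\Omega_{r}$ lies above a smooth graph $\varphi_{r} = \varphi + O(r)$, and the second part of \eqref{count} holds. The first part holds because small balls $B(p,R)$ centred on $\Phi(\overline{O})$ have $\sigma$-measure $\sim_{n} R^{Q-1}$.

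Translate $p_{i}$ to the origin, dilate by $1/r$, and divide $b_{r}$ and $\tilde{u} - u(p_{i})$ by $r$. Write $\nu,v$ for the values at $p_{i}$. On $B(0,2M)$, the rescaled functions differ from
\[ \ell_{\nu} - \epsilon\psi_{M} \qquad \text{and} \qquad \ell_{v} + \epsilon w_{M} \]
by $o(1)$ in every $C^{k}$ as $r \to 0$, uniformly in $i$. A Taylor expansion in $\epsilon$, together with $|\nu - \nu_{0}| \leq 3\epsilon$, gives \eqref{expand}. Since $\ip{v}{\nu} = 0$, the rescaled data $r\Delta\tilde{u}$ and $\ip{\nabla\tilde{u}}{\nu_{r}}$ in \eqref{error} are, up to $o(1)$,
\[ \epsilon\Delta w_{M} \qquad \text{and} \qquad \frac{\epsilon(X_{\nu}w_{M} - X_{v}\psi_{M}) - \epsilon^{2}\ip{\nabla w_{M}}{\nabla\psi_{M}}}{|\nu - \epsilon\nabla\psi_{M}|}. \]
Divide by $\epsilon$ and let $\kappa \to 0$. We are left with $\Delta w_{M}$ on $\{\ell_{\nu_{0}} > 0\}$ and $X_{\nu_{0}}w_{M} - X_{v_{0}}\psi_{M}$ on $P$. By the definition of a ripple, these functions and their derivatives decay faster than any power of $M$. So, for $M$ large, $\kappa(M)$ small, and $r$ small, the rescaled data have $C^{k}$ norm at most $\tau := M^{-10Q}\epsilon$ on every unit ball. Here $k$ is given by Proposition \ref{p:KN} for $j \leq 2$.

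The contribution of each $B_{i}$ to the right hand side of \eqref{error} vanishes for constant $\phi$. Indeed, let $\zeta \in C_{c}^{\infty}(2B_{i})$ equal $1$ on $B_{i}$. By \eqref{div}, the contribution for $\phi = 1$ is
\[ -\int_{\Omega_{r}} \ip{\nabla\tilde{u}}{\nabla\zeta} = -\int_{\Omega} \ip{\nabla u}{\nabla\zeta} = 0. \]
We may therefore take $\phi = E$ and subtract a different constant on each $B_{i}$. The local form of \eqref{trace}, in the direction $\nu_{0}$, gives
\[ \|\nabla E\|_{2}^{2} \lesssim \tau M(Mr)^{Q/2}\sum_{i} \|\nabla E\|_{L^{2}(\Omega_{r} \cap CB_{i})}, \qquad \text{so} \qquad \|\nabla E\|_{2}^{2} \lesssim \tau^{2}M^{Q+2}r\fn. \]
Also $\|\nabla(\tilde{u} - u)\|_{2}^{2} = O(r)$, so the modification is fine. Proposition \ref{p:KN} on $r$-balls now bounds the integral in \eqref{Ebound}, for $m = 2$, by $C\tau^{2}M^{Q+2}\fn \lesssim M^{-2Q}\epsilon^{2}\fn$. The case $m = 1$ follows from Cauchy--Schwarz, since $\sigma(\Phi_{r}(O)) \lesssim M^{Q-1}\fn$ by \eqref{count}. \end{proof}

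\section{The drag appears}\label{s:drag}

We now construct the ripples. This is where non-commutativity is used.

\begin{proposition}\label{p:drag} Let $v_{0}$ be a unit vector.
\begin{enumerate}
\item Suppose that $n \geq 2$ and $v_{0} \perp e,Je$. For every non-zero $a \in \operatorname{span}\{v_{0},e,Je\}$ there is a ripple with direction $v_{0}$ such that
\[ \mathcal{D}(a) := \int_{P} \psi \, X_{e}X_{a}w \, d\sigma > 0. \]
\item Suppose that $n = 1$. For every $\Lambda \geq 1$ there is a ripple with direction $v_{0}$ such that
\[ V := \int_{P} (X_{v_{0}}\psi)^{2} \, d\sigma > 0, \quad \int_{P} (X_{v_{0}}w)^{2} \, d\sigma \leq \frac{V}{\Lambda}, \quad \mathcal{D} := \int_{P} \psi \, Tw \, d\sigma \geq \Lambda V. \]
\end{enumerate} \end{proposition}

\begin{proof} Write $z = x\nu_{0} + yv_{0} + z'$ with $z' \in \{\nu_{0},v_{0}\}^{\perp} \cong \C^{n-1}$, and let $\tau := t + xy/2$. In these coordinates,
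\[ X_{\nu_{0}} = \partial_{x}, \qquad X_{v_{0}} = \partial_{y} + x\partial_{\tau}, \qquad X_{a} = \partial_{a} + \tfrac{1}{2}\omega(z',a)\partial_{\tau} \quad \text{for } a \in \C^{n-1}. \]
Fix $\xi \in \R$ and $\lambda > 0$. On functions $\exp(i\xi y + i\lambda\tau)h(z')$, the last field acts as $Y_{a} := \partial_{a} + \tfrac{i\lambda}{2}\omega(z',a)$. In case (1), let $h_{k}$ be the $L^{2}(\C^{n-1})$-normalisation of
\[ (\ip{z'}{e} + i\ip{z'}{Je})^{k}\exp(-\lambda|z'|^{2}/4), \qquad k \geq 0. \]
These functions are orthonormal, and differentiation gives
\begin{equation}\label{ladder} \begin{split} Y_{e}h_{k} & = \sqrt{\lambda/2} \, (\sqrt{k} \, h_{k-1} - \sqrt{k+1} \, h_{k+1}),\\ Y_{Je}h_{k} & = i\sqrt{\lambda/2} \, (\sqrt{k} \, h_{k-1} + \sqrt{k+1} \, h_{k+1}). \end{split} \end{equation}
Also $\sum Y_{a}^{2}h_{k} = -(2k + n - 1)\lambda h_{k}$, where $a$ runs over an orthonormal basis. In case (2), we only use $k = 0$ and $h_{0} = 1$. The function $f_{k}(x)\exp(i\xi y + i\lambda\tau)h_{k}$ is harmonic if
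\[ f_{k}'' = \big((\xi + \lambda x)^{2} + (2k + n - 1)\lambda\big)f_{k}. \]
One solution is the parabolic cylinder function
\[ f_{k}(x) := \int_{0}^{\infty} s^{k + n/2 - 1}\exp\Big(-\frac{(\xi + \lambda x)^{2}}{2\lambda} - \sqrt{2/\lambda} \, (\xi + \lambda x)s - \frac{s^{2}}{2}\Big) \, ds. \]
It is smooth in $(x,\xi,\lambda)$, and it decays rapidly with all derivatives as $x \to +\infty$. It is positive and convex, so $m_{k} := -f_{k}(0)/f_{k}'(0) > 0$. Integrating the derivative of the Wronskian,
\[ f_{k}(0)f_{l}(0)\Big(\frac{1}{m_{k}} - \frac{1}{m_{l}}\Big) = 2\lambda(k - l)\int_{0}^{\infty} f_{k}f_{l} \, dx. \]
Hence $m_{0} > m_{1} > m_{2}$.

Let $h = \sum c_{k}h_{k}$ be a finite sum with constant coefficients, and let $\beta \in C^{\infty}_{c}(\R \times (0,\infty))$ be real and non-zero. Define
\begin{align*} \psi & := \operatorname{Re}\iint \beta(\xi,\lambda)\exp(i\xi y + i\lambda\tau) \, h \, d\xi \, d\lambda && \text{on } \{x = 0\},\\
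w & := \operatorname{Re}\iint \beta(\xi,\lambda)\exp(i\xi y + i\lambda\tau) \, i\xi\sum_{k} c_{k}\frac{f_{k}(x)}{f_{k}'(0)}h_{k} \, d\xi \, d\lambda && \text{on } \{x \geq 0\}. \end{align*}
Using cut-offs in $x$, these extend to Schwartz functions, and they form a ripple. On $P$, the frequency $(\xi,\lambda)$ of $w$ has profile $-i\xi\mathbf{m}h$, where $\mathbf{m}h := \sum m_{k}c_{k}h_{k}$.

In case (1), Plancherel's theorem in $(y,\tau)$ gives $\mathcal{D}(a) = 2\pi^{2}\iint \beta^{2}d(a) \, d\xi \, d\lambda$. Here $d$ is linear in $a$, continuous in $(\xi,\lambda)$, and given by
\[ d(v_{0}) = \xi^{2}\operatorname{Re}\ip{Y_{e}\mathbf{m}h}{h}, \quad d(e) = \xi\operatorname{Im}\ip{Y_{e}^{2}\mathbf{m}h}{h}, \quad d(Je) = \xi\operatorname{Im}\ip{Y_{e}Y_{Je}\mathbf{m}h}{h}, \]
where the inner product is linear in the first variable. At $\lambda = 2$, the formulas \eqref{ladder} yield the following values. The entries marked $\ast$ will not be needed.
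\[ \begin{array}{c|ccc} h & d(Je) & d(v_{0}) & d(e) \\ \hline h_{0} & \xi m_{0} & 0 & 0 \\ h_{0} \pm h_{1} & \ast & \pm\xi^{2}(m_{1} - m_{0}) & 0 \\ h_{0} \pm ih_{2} & \ast & 0 & \pm\sqrt{2} \, \xi(m_{2} - m_{0}) \end{array} \]
If $a$ has a $Je$-component, use the first row. If it has none, but has a $v_{0}$-component, use the second row. Otherwise use the third. In each case, a choice of $\xi = \pm 1$ and of the sign in $h$ makes $d(a) > 0$. It remains to take $\beta$ supported near $(\xi,2)$.

In case (2), Plancherel's theorem expresses the three quantities as the integrals of $\xi^{2}$, $\xi^{4}m_{0}^{2}$, and $\xi\lambda m_{0}$ against $2\pi^{2}\beta^{2}$. The function $m_{0}$ is positive and continuous at $(0,2)$. So it suffices to take $\beta$ supported very near $(\xi_{0},2)$, with $\xi_{0} > 0$ small. \end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Fix $\alpha \in (0,1]$. A \emph{state} is a pair $(N_{\circ},v_{\circ})$ with $\ip{N_{\circ}}{e} = 1$ and $\ip{N_{\circ}}{v_{\circ}} = 0$. We will find constants $\epsilon,\gamma \in (0,1/10)$ and a function $0 \leq F(N,v) \leq 2|v|^{\alpha}$, which is $\alpha$-homogeneous in $v$ and continuous on the open set $\{F > 0\}$, with the following property.

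\medskip
\noindent\textbf{(G)} \emph{For every state with $F(N_{\circ},v_{\circ}) > 0$ there is a state $(N^{\ast},v_{\circ})$ such that the following holds. If $O \Subset U$ is non-empty and open, and $|N - N^{\ast}| < \epsilon^{3}$ and $|v - v_{\circ}| < \epsilon^{3}|v_{\circ}|$ on $\overline{O}$, then some fine modification in $O$ satisfies, for all small $r$,}
\begin{equation}\label{gain} \int_{O} F(N_{r},v_{r}) \, dq > (1 + 4\gamma)F(N_{\circ},v_{\circ})|O|. \end{equation}

In proving (G), we may divide $u$ and $g$ by a constant and assume that $|v_{\circ}| = 1$. The modification will be \eqref{ripple}. We call a quantity \emph{negligible} if its ratio to $\epsilon^{2}\fn$ can be made arbitrarily small by choosing first $M$ large, then $\epsilon$ small, and finally $r$ small. The choices of $M$ and $\epsilon$ must be independent of $\varphi$, $O$, and the state. Note that
\begin{equation}\label{vr} v_{r} = v_{\circ} + \Big(\epsilon\sum_{i} (\nabla w_{M})^{(i)} + \nabla E\Big) \circ \Phi_{r} + O(\epsilon^{3}) \qquad \text{on } O. \end{equation}

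\subsection{The case $n \geq 2$} By Proposition \ref{p:drag}(1) and compactness, there are $c_{0} > 0$ and finitely many ripples with direction $v_{0}$ such that every $a \in \operatorname{span}\{v_{0},e,Je\}$ has $\mathcal{D}(a) \geq 2c_{0}|a|$ for one of them. Unitary maps fixing $e$ transfer this family to every unit vector $v_{0} \perp e,Je$, with the same constants. Let $\kappa = \kappa(M)$ be valid in Lemma \ref{l:ripple} for the whole family. Let $\Pi$ be the orthogonal projection onto $\operatorname{span}\{e,Je\}$, and set
\[ f(v) := |v|^{\alpha}\Big(1 - \frac{16|\Pi v|^{2}}{\kappa^{2}|v|^{2}}\Big), \qquad f(0) := 0, \qquad F(N,v) := f(v)_{+}\mathbf{1}_{\{|N| < 10/\epsilon\}}. \]

Suppose that $f(v_{\circ}) > 0$, and let $v_{0}$ be the unit vector in the direction of $v_{\circ} - \Pi v_{\circ}$. Then $|v_{\circ} - v_{0}| \leq \kappa/2$, and $\nu_{0} = -Jv_{0}$ is orthogonal to $v_{\circ}$ and $e$. Tilting $\nu_{0}$ towards the component of $e$ orthogonal to $v_{\circ}$, we find a unit vector $\nu^{\ast} \perp v_{\circ}$ with $\ip{\nu^{\ast}}{e} = \epsilon$ and $|\nu^{\ast} - \nu_{0}| \leq 2\epsilon$. Put $N^{\ast} := \nu^{\ast}/\epsilon$. The hypotheses of (G) now imply \eqref{hyp} and $\ip{\nu}{e} \leq 2\epsilon$. By \eqref{count},
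\begin{equation}\label{steep} |N_{r}| \leq 6/\epsilon \ \text{ and } \ dq \leq 4\epsilon \, d\sigma \ \text{ on } \Phi_{r}(O), \qquad |O| \sim \epsilon M^{Q-1}\fn. \end{equation}

Let $a$ be the Euclidean gradient of $f$ at $v_{\circ}$. It lies in $\operatorname{span}\{v_{0},e,Je\}$. Also $|a| \sim_{M,\alpha} 1$, because $f$ has no critical points in $\{v \neq 0 : f(v) \geq 0\}$. Use a ripple with $\mathcal{D}(a) \geq 2c_{0}|a|$. Taylor's formula and $f_{+} \geq 0$ give
\begin{equation}\label{taylor} f(v')_{+} \geq f(v_{\circ}) + \ip{a}{v' - v_{\circ}} - C_{M}|v' - v_{\circ}|^{2}, \qquad v' \in \R^{2n}. \end{equation}
We put $v' = v_{r}$ and integrate over $O$. By \eqref{vr}, \eqref{steep}, and \eqref{Ebound}, the quadratic term contributes $O_{M}(\epsilon^{3}\fn)$. In the linear term, $\nabla E$ contributes $O(|a|M^{-1}\epsilon^{2}\fn)$, and the last term of \eqref{vr} contributes $O_{M}(\epsilon^{4}\fn)$.

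For the main term, \eqref{div} and \eqref{expand} give
\begin{align*} r^{1-Q}\int_{O} (X_{a}w_{M})^{(i)} \circ \Phi_{r} \, dq & = -r^{-Q}\int_{\Omega_{r}} (X_{e}X_{a}w_{M})^{(i)}\\
& = \ip{\nu(p_{i})}{e}\int_{\{\ell_{\nu(p_{i})} = 0\}} X_{a}w_{M} \, d\sigma + \epsilon\int_{P} \psi_{M}X_{e}X_{a}w_{M} \, d\sigma + O_{M}(\epsilon^{2}). \end{align*}
The field $X_{a}$ is tangent to $P$, so $\int_{P} X_{a}w_{M} \, d\sigma = 0$. Since $|\nu(p_{i}) - \nu_{0}| \leq 3\epsilon$, the first term is $O_{M}(\epsilon^{2})$. The second integral tends to $\mathcal{D}(a)$ as $M \to \infty$. Summing over $i$, we see that the main term contributes $\mathcal{D}(a)\epsilon^{2}\fn$, and all the errors are $|a|$ times a negligible quantity. For suitable $M$ and $\epsilon$, therefore,
\[ \int_{O} F(N_{r},v_{r}) \, dq \geq f(v_{\circ})|O| + c_{0}|a|\epsilon^{2}\fn \geq (f(v_{\circ}) + c_{M,\alpha}\epsilon)|O|. \]
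Since $f(v_{\circ}) \leq 1$, this proves (G). We record that $|N^{\ast} - N_{\circ}| \leq 11/\epsilon$.

\subsection{The case $n = 1$} Write $N = e + \theta Je$ and $k := \ip{v}{JN}$. Let $S > 0$ be any sufficiently small number, and set
\[ H(\theta) := \exp(-\theta^{2}/S^{2}) - \exp(-1), \qquad F(N,v) := k_{+}^{\alpha}H(\theta)_{+}. \]
Consider a state with $F > 0$ and $|v_{\circ}| = 1$. Then $|\theta_{\circ}| < S$, $k_{\circ} = (1 + \theta_{\circ}^{2})^{1/2}$, and $v_{\circ} = JN_{\circ}/k_{\circ}$. Take $N^{\ast} := N_{\circ}$ and $v_{0} := v_{\circ}$, so that $\nu_{0} = N_{\circ}/k_{\circ}$ and \eqref{hyp} holds. We use a fixed ripple from Proposition \ref{p:drag}(2), rotated to have direction $v_{0}$, with $\Lambda \geq S^{-2}$ to be chosen. Now $|O| \sim M^{Q-1}\fn$. Put $\hat{\theta} := \theta_{r} - \theta_{\circ}$ and $\hat{k} := k_{r}/k_{\circ} - 1$. We claim that, up to negligible errors,
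\begin{equation}\label{moments} \int_{O} \hat{\theta} = 0, \qquad \int_{O} \hat{\theta}^{2} = k_{\circ}^{3}V\epsilon^{2}\fn, \qquad \int_{O} \hat{k}^{2} \leq 10S^{2}V\epsilon^{2}\fn, \qquad \int_{O} \hat{k} = \frac{\mathcal{D}}{k_{\circ}}\epsilon^{2}\fn. \end{equation}

Fix $\zeta \in C_{c}^{\infty}(O \cdot \R e)$ equal to $1$ on a fixed neighbourhood of all the balls $B_{i}$. Applying \eqref{div} to $\zeta$ on $\Omega$ and on $\Omega_{r}$ gives $\int (N_{r} - N) \, dq = 0$, and the first claim follows. The normal $\nu_{r}$ is $\nu_{0}$ turned through the angle $-\epsilon\sum_{i} (X_{v_{0}}\psi_{M})^{(i)} + O(\epsilon^{2})$. Since $\theta$ is the tangent of the angle from $e$ to $\nu$, we obtain from \eqref{vr} that, on $\Phi_{r}(O)$,
\[ \hat{\theta} = -\epsilon k_{\circ}^{2}\sum_{i} (X_{v_{0}}\psi_{M})^{(i)} + O(\epsilon^{2}), \qquad |\hat{k}| \leq \epsilon\sum_{i} |X_{v_{0}}w_{M}|^{(i)} + S|\hat{\theta}| + O(|\nabla E| + \epsilon^{2}). \]
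As $dq = (k_{\circ}^{-1} + O(\epsilon)) \, d\sigma$, these formulas and \eqref{Ebound} give the second and third claims.

For the last claim, use \eqref{div} and $[X_{e},X_{Je}] = T$ to get
\[ \int \ip{(\nabla h) \circ \Phi_{r}}{JN_{r}} \, dq = -\int_{\Omega_{r}} Th \]
for compactly supported $h$. Normalise the additive constant in $u_{r}$ so that $E \to 0$ in the local $L^{2}$ norms of \eqref{trace}. Apply the identity to $h = \zeta u_{r}$, and subtract the same identity for $\zeta u$ on $\Omega$. By \eqref{local}, as $r \to 0$,
\[ \int_{O} (k_{r} - k) \, dq = -\frac{\epsilon}{r}\sum_{i} \int_{\Omega_{r}} (Tw_{M})^{(i)} - \int_{\Omega_{r}} T(\zeta E) + o(1). \]
The function $Tw_{M}$ has integral zero over every half-space $\{\ell_{\nu} > 0\}$. So, by \eqref{expand}, the first term on the right is $\mathcal{D}\epsilon^{2}\fn$ up to a negligible error. For the second term, \eqref{div} and an integration by parts give
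\[ \int_{\Omega_{r}} T(\zeta E) = \int [(\zeta E) \circ \Phi_{r}] \, T\varphi \, dq - \int (\varphi_{r} - \varphi) \, T(E \circ \Phi_{r}) \, dq. \]
The first integral tends to zero with $r$. In the second one, $|\varphi_{r} - \varphi| \lesssim \epsilon r$ and $|T(E \circ \Phi_{r})| \lesssim |\nabla^{2}E| + |\nabla E|/r$, so it is negligible by \eqref{Ebound}. This proves \eqref{moments}.

We have $|H| \leq 1$, $|H'| \leq 1/S$, and $\hat{\theta} = O(\epsilon)$. Hence, with absolute constants $C$,
\begin{align*} k_{\circ}^{-\alpha}F(N_{r},v_{r}) & \geq (1 + \alpha\hat{k})H(\theta_{r}) - C\hat{k}^{2}\\
& \geq (1 + \alpha\hat{k})H(\theta_{\circ}) + H'(\theta_{\circ})\hat{\theta} + \tfrac{1}{2}H''(\theta_{\circ})\hat{\theta}^{2} - S^{-1}|\hat{\theta}\hat{k}| - C\hat{k}^{2} - O(\epsilon^{3}). \end{align*}
Integrate, and use \eqref{moments}, Cauchy--Schwarz, and $\mathcal{D} \geq \Lambda V$. Up to a negligible error,
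\[ k_{\circ}^{-\alpha}\int_{O} F(N_{r},v_{r}) \, dq \geq H(\theta_{\circ})|O| + \Big(\tfrac{1}{2}k_{\circ}^{3}H''(\theta_{\circ}) - C + \tfrac{1}{2}\alpha\Lambda H(\theta_{\circ})\Big)V\epsilon^{2}\fn. \]
If $\theta_{\circ}^{2} \geq 3S^{2}/4$, then $H''(\theta_{\circ}) \geq S^{-2}/3$, and the bracket exceeds $1$ for small $S$. Otherwise $H(\theta_{\circ}) \geq 1/10$, and the bracket exceeds $1$ for $\Lambda = \Lambda(S,\alpha)$ large. This proves (G). We record that $|\theta_{r}| < 2S$ on $O$ if $\epsilon$ is small.

\subsection{The iteration} Let $S_{0} := 40/(\gamma\epsilon)$ if $n \geq 2$, and $S_{0} := 2S$ if $n = 1$. Call $\varphi \in C^{\infty}_{c}(U)$ \emph{admissible} if $|N - e| \leq S_{0}$, and define $I(\varphi) := \int_{U} F(N,v) \, dq$.

\begin{lemma}\label{l:step} Let $\varphi$ be admissible with $I(\varphi) > 0$, and let $\delta > 0$. Then there is an admissible $\varphi'$ such that
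\[ \varphi - \delta \leq \varphi' \leq \varphi, \qquad \|\nabla(u' - u)\|_{L^{2}(\Omega)} \leq \delta, \qquad I(\varphi') \geq (1 + \gamma)I(\varphi). \] \end{lemma}

\begin{proof} Apply Lemma \ref{l:corr} on $O := U \cap \{F(N,v) > 0\}$, with $G := F(N,v)$, $\eta := \gamma$, the vectors $N^{\ast}$ given by (G), and the tolerance $\min\{\epsilon^{3},S_{0}/2\}$. We can take $\Lambda = 11/\epsilon$ there if $n \geq 2$, and $\Lambda = 0$ if $n = 1$. For a small fixed $r$, the result is admissible, and the hypotheses of (G) hold on each $O_{j}$ for the state $(N(q_{j}),v(q_{j}))$.

Next, apply (G) in $O_{1},O_{2},\ldots$, one set at a time, choosing a new small $r$ at each step. By \eqref{local}, this can be done so that the strict inequalities in (G) persist on the sets not yet treated, and \eqref{gain} persists on the sets already treated. Since the corrugated graph lies strictly below $\varphi$ on $\overline{O_{j}}$, we can also keep every graph between $\varphi - \delta$ and $\varphi$, and keep the total change of $\nabla u$ in $L^{2}(\Omega)$ below $\delta$. The final function $\varphi'$ is admissible, and
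\[ I(\varphi') \geq (1 + 4\gamma)\sum_{j} G(q_{j})|O_{j}| \geq (1 + 4\gamma)(1 - 2\gamma)I(\varphi) \geq (1 + \gamma)I(\varphi). \qedhere \] \end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}] We first choose $g$ and $U$ so that $I(0) > 0$. If $n \geq 2$, let $\mathcal{R}(z,t) := (2\Pi z - z,t)$ and $a := e_{2}$. If $n = 1$, let $\mathcal{R}(xe + yJe,t) := (xe - yJe,-t)$ and $a := Je$. In both cases, $\mathcal{R}$ is an automorphism preserving $\Delta$ and the half-space $\Omega_{0} = \{\ell_{e} > 0\}$, and $\mathcal{R}a = -a$.

Take a non-zero $h \in C^{\infty}_{c}(\W)$, and let $u$ be the solution in $\Omega_{0}$ with datum $g_{0} := X_{a}h$. Since $0 < \|\nabla u\|_{2}^{2} = -\int hX_{a}u \, dq$, we may assume after a left translation that $X_{a}u(0) \neq 0$. The datum $g_{1} := g_{0} - g_{0} \circ \mathcal{R}$ vanishes at $0$. The gradient at $0$ of its solution is a non-zero vector reversed by $\mathcal{R}$. So $F > 0$ at $q = 0$, after changing the sign of $h$ if necessary. Let $\chi$ be an $\mathcal{R}$-invariant cut-off, equal to $1$ near $0$. Then $(\chi \circ \delta_{1/r})g_{1}$ is a datum. By scaling and Proposition \ref{p:KN}, its solution has gradient $O(r)$ at $0$. We take $g := (1 - \chi \circ \delta_{1/r})g_{1}$ with $r$ small, and let $U$ be a small neighbourhood of $0$.

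Starting from $\varphi_{0} = 0$, Lemma \ref{l:step} produces admissible functions $\varphi_{0} \geq \varphi_{1} \geq \cdots$ with $I(\varphi_{j}) \geq (1 + \gamma)^{j}I(0)$. Once $\varphi_{j}$ has been chosen, pick $s_{j} > 0$ so small that
\[ \int_{U} |\nabla u_{j}(\Phi_{j}(q) \cdot s_{j}e)|^{\alpha} \, dq \geq \tfrac{1}{4}I(\varphi_{j}). \]
The set $K_{j} := \Phi_{j}(\overline{U}) \cdot s_{j}e$ is compact in $\Omega_{j}$. By \eqref{interior}, we can choose the successive values of $\delta$ to be summable, and so small that $|\nabla u_{l} - \nabla u_{j}| \leq 1$ on $K_{j}$ for all $l \geq j$.

The functions $\varphi_{j}$ converge uniformly to some $\varphi$ supported in $\overline{U}$. By Lemma \ref{l:cone}, $\Omega = \bigcup_{j} \Omega_{j}$ is an intrinsic $L$-Lipschitz domain with $L \lesssim \max\{S_{0},\sqrt{S_{0}}\}$. For $n = 1$, this is as small as we wish. By \eqref{trace} on $\Omega_{0}$, the fields $\mathbf{1}_{\Omega_{j}}\nabla u_{j}$ are bounded in $L^{2}(\Omega)$. They converge in $L^{2}(\Omega_{l})$ for each $l$, hence weakly in $L^{2}(\Omega)$, to the gradient of some $u \in \mathcal{E}(\Omega)$. Every $\phi \in \mathcal{E}(\Omega)$ restricts to a test function on $\Omega_{j}$, and the boundaries agree over $\spt g$. So \eqref{weak} passes to the limit, and $u$ is the solution with datum $g$. Finally, $\Phi_{j}(q) \cdot s_{j}e$ lies on the ray $\{\Phi(q) \cdot se : s > 0\}$, and therefore
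\[ \int_{U} [(\nabla u)^{\ast}]^{\alpha} \, d\mu \geq \tfrac{1}{4}(1 + \gamma)^{j}I(0) - |U| \qquad \text{for all } j \geq 0. \qedhere \] \end{proof}

\section{Small Lipschitz constants}\label{s:small}

In this section, $n \geq 2$, and $\Omega$ is an intrinsic $L$-Lipschitz domain with $L \leq 1$. We write $\Gamma := \partial\Omega$ and $\epsilon := L^{1/4}$.

\subsection{Reminder on $\beta$-numbers} For $p \in \Gamma$, let
\[ \beta(p,r)^{2} := \inf\Big\{r^{-Q-1}\int_{\Gamma \cap B(p,r)} \ell^{2} \, d\mu : \ell \text{ is affine and } X_{e}\ell = 1\Big\}. \]
The competitor $\ell_{e} - \ell_{e}(p)$ shows that $\beta \lesssim L$. If $p = 0$, then $\Gamma \cap B(p,r)$ contains the graph over a ball in $\W$ of radius $r/2$. By left translation,
\begin{equation}\label{norms} |\ell(p)| + r|\nabla\ell| \lesssim \Big(\fint_{\Gamma \cap B(p,r)} \ell^{2} \, d\mu\Big)^{1/2} \quad \text{for affine } \ell \text{ with } X_{e}\ell = 0. \end{equation}
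Chousionis, Li, and Young \cite{CLY1} proved that, for $n \geq 2$, $L = 1$, and $p_{0} \in \Gamma$,
\begin{equation}\label{CLY} \int_{0}^{R}\int_{\Gamma \cap B(p_{0},R)} \beta(p,r)^{2} \, d\mu(p) \, \frac{dr}{r} \lesssim R^{Q-1}. \end{equation}
They normalise $|\nabla\ell| = 1$ instead of $X_{e}\ell = 1$. Their version implies \eqref{CLY}: by \eqref{norms}, a competitor with $|\nabla\ell| = 1$ and $|X_{e}\ell|$ small gives a value $\gtrsim 1$, and any other competitor can be divided by $X_{e}\ell$.

\begin{lemma}\label{l:beta} The left hand side of \eqref{CLY} is $\lesssim \epsilon^{2}R^{Q-1}$. \end{lemma}

\begin{proof} Let $\lambda := L^{-1/2}$. Let $\Theta$ be the automorphism which multiplies $e$ by $\lambda$, divides $Je$ by $\lambda$, and fixes the remaining coordinates. For $q \in \W$ we have $\|\Theta q\| \leq \|q\| \leq \lambda\|\Theta q\|$. So $\widetilde{\Gamma} := \Theta\Gamma$ is an intrinsic $1$-Lipschitz graph, and $\Theta|_{\Gamma}$ is Lipschitz with an absolute constant. Moreover, $\Theta_{\sharp}\mu = \lambda\tilde{\mu}$.

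Let $B$ be a ball of radius $r$ centred on $\widetilde{\Gamma}$, and let $\ell$ be optimal for $\tilde{\beta}(CB)$. Use $\lambda^{-1}\ell \circ \Theta$ as the competitor for every $p \in \Gamma \cap \Theta^{-1}B$. Fubini's theorem gives
\[ \int_{\Theta^{-1}B} \beta(p,r)^{2} \, d\mu \lesssim \frac{1}{\lambda^{2}r^{2}}\int_{\Theta^{-1}(CB)} (\ell \circ \Theta)^{2} \, d\mu = \frac{1}{\lambda r^{2}}\int_{CB} \ell^{2} \, d\tilde{\mu} \lesssim \frac{1}{\lambda}\int_{B} \tilde{\beta}(\cdot,2Cr)^{2} \, d\tilde{\mu}. \]
Sum over a boundedly overlapping cover of $\widetilde{\Gamma} \cap B(\Theta p_{0},CR)$, and apply \eqref{CLY} to $\widetilde{\Gamma}$. \end{proof}

\subsection{A regularised distance} Take a Whitney cover of $\Omega$ by balls $W$ of radii $r_{W}$, with a smooth partition of unity $\{\chi_{W}\}$. Let $p_{W} \in \Gamma$ be closest to $W$, let $\ell_{W}$ be optimal for $\beta_{W} := \beta(p_{W},Cr_{W})$ with $C$ large, and put
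\[ \varrho := \sum_{W} \chi_{W}\ell_{W}. \]
By \eqref{norms}, the affine function $\ell_{W} - \ell_{e} + \ell_{e}(p_{W})$ is $O(Lr_{W})$ on $W$. If $W'$ meets $W$, then $\ell_{W} - \ell_{W'}$ is $O((\beta_{W} + \beta_{W'})r_{W})$ on $W$. So, for small $L$,
\[ \varrho \sim \dist(\cdot,\Gamma), \qquad |\nabla\varrho - e| \lesssim L, \qquad \sup_{W}|\nabla^{k}\varrho| \lesssim_{k} r_{W}^{1-k}\max_{W' \cap W \neq \emptyset} \beta_{W'} \quad (k \geq 2). \]
For $c > 0$, let $D := \{\varrho > c\}$ and $\rho := \varrho - c$. Then $D$ is a smooth intrinsic Lipschitz domain with $|\nu - e| \lesssim L$, and $\rho \sim \dist(\cdot,\partial D)$. For a smooth function $a$ on $\overline{D}$, define
\[ [a] := \|a\|_{\infty} + \sup_{p \in \partial D, \, R > 0}\Big(R^{1-Q}\int_{D \cap B(p,R)} \rho|\nabla a|^{2}\Big)^{1/2}. \]
Then $[aa'] \leq [a][a']$, and
\begin{equation}\label{rho} [\nabla\rho - e] \lesssim \epsilon \end{equation}
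uniformly in $c$. For $R \geq c$, this follows from Lemma \ref{l:beta}. For $R < c$, it follows from $|\nabla^{2}\rho| \lesssim L/c$.

\subsection{The a priori estimate} Let $u$ be the solution in $D$ with a smooth datum $g$. We write $\mu$ for the boundary measure of $D$, and
\[ u_{j} := X_{j}u, \qquad (h,h')_{\rho} := \int_{D} \rho hh', \qquad \mathsf{A} := \|(\nabla u)^{\ast}\|_{L^{2}(\mu)}, \qquad \mathsf{S} := \|\nabla^{2}u\|_{\rho}. \]
Any fixed aperture is allowed. We also put $\nabla' := (X_{2},\ldots,X_{2n-1})$ and $\Delta' := \sum_{k \geq 2} X_{k}^{2}$.

\begin{proposition}\label{p:apriori} If $L$ is small enough, then $\mathsf{A} + \mathsf{S} \lesssim \|g\|_{L^{2}(\mu)}$, uniformly in $c$. \end{proposition}

\begin{proof} Since $\nabla u \in L^{2}(D)$, Proposition \ref{p:KN} at scale $c$ and \eqref{interior} show that $\mathsf{A} < \infty$ and $\varrho^{k}\nabla^{k+1}u \in L^{2}(D)$ for all $k \geq 0$. This justifies the integrations by parts below. We write $\mathsf{R}$ for any quantity of size $O(\epsilon(\mathsf{A}^{2} + \mathsf{S}^{2}))$. The letters $f,f'$ denote components of $\nabla u$, and $h$ denotes a component of $\nabla^{2}u$. Because $T = [X_{2},X_{3}]$ and $\Delta u = 0$, there are constant matrices $A_{k}$ such that
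\begin{equation}\label{system} X_{0}\nabla u = \sum_{k \geq 1} A_{k}X_{k}\nabla u. \end{equation}

\emph{Step 1: integration by parts.} Let $\mathsf{B} < \infty$ be the supremum of $|\int_{D} afh|$ over all $f,h$ and all $a$ with $[a] \leq 1$. We claim that $\mathsf{B} \lesssim \mathsf{A}^{2} + \mathsf{S}^{2}$. By \eqref{system}, it suffices to consider $h = X_{j}f'$ with $j \geq 1$. Carleson's embedding theorem gives $\|\nabla(af)\|_{\rho} \lesssim \mathsf{A} + \mathsf{S}$. Hence
\[ \int afh = \int (1 - X_{0}\rho)afh - \int \rho X_{0}(afh) = -\int \rho afX_{0}h + O(\epsilon\mathsf{B} + \mathsf{A}^{2} + \mathsf{S}^{2}). \]
Now $X_{0}h = X_{j}X_{0}f' + \omega(e,e_{j})[X_{2},X_{3}]f'$ is a sum of terms $\pm X_{k}h'$, with $k \geq 1$ and $h'$ a component of $\nabla^{2}u$. For each of them, \eqref{rho} gives
\[ -\int \rho afX_{k}h' = \int (X_{k}\rho)afh' + (X_{k}(af),h')_{\rho} = O(\epsilon\mathsf{B} + \mathsf{A}^{2} + \mathsf{S}^{2}). \]
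The claim follows by absorbing $\epsilon\mathsf{B}$. As a consequence,
\begin{equation}\label{parts} (f,X_{k}h)_{\rho} = -(X_{k}f,h)_{\rho} + \mathsf{R}, \qquad k \geq 1. \end{equation}
In the same way,
\[ \frac{1}{2}\int_{\partial D} f^{2} \, d\mu = -\int_{D} fX_{0}f = \|X_{0}f\|_{\rho}^{2} + (f,X_{0}^{2}f)_{\rho} + \mathsf{R} = \|\nabla f\|_{\rho}^{2} + (f,\Delta f)_{\rho} + \mathsf{R}. \]
If $e_{j'} = \pm Je_{j}$, then $\Delta u_{j} = \pm 2Tu_{j'} = \pm 2[X_{2},X_{3}]u_{j'}$. So \eqref{parts} and Cauchy--Schwarz give
\begin{equation}\label{green} \Big|\frac{1}{2}\int_{\partial D} u_{j}^{2} \, d\mu - \|\nabla u_{j}\|_{\rho}^{2}\Big| \leq \|\nabla'u_{j}\|_{\rho}^{2} + \|\nabla'u_{j'}\|_{\rho}^{2} + \mathsf{R}. \end{equation}

\emph{Step 2: absorbing the commutator.} The field $X_{1}$ commutes with $\nabla'$. Applying \eqref{parts} twice, we find $(X_{1}^{2}u,\Delta'u)_{\rho} = \|\nabla'u_{1}\|_{\rho}^{2} + \mathsf{R}$. Therefore
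\[ \|X_{0}^{2}u\|_{\rho}^{2} = \|X_{1}^{2}u + \Delta'u\|_{\rho}^{2} \geq 4(X_{1}^{2}u,\Delta'u)_{\rho} = 4\|\nabla'u_{1}\|_{\rho}^{2} + \mathsf{R}. \]
Since $\|\nabla u_{0}\|_{\rho}^{2} \geq \|X_{0}^{2}u\|_{\rho}^{2} + \|\nabla'u_{0}\|_{\rho}^{2}$, the case $j = 0$ of \eqref{green} yields
\begin{equation}\label{coercive} \frac{3}{4}\|X_{0}^{2}u\|_{\rho}^{2} \leq \frac{1}{2}\int_{\partial D} u_{0}^{2} \, d\mu + \mathsf{R} \lesssim \|g\|_{2}^{2} + \mathsf{R}. \end{equation}
The last step uses $g = -\ip{\nabla u}{N} = -u_{0} + O(L|\nabla u|)$.

\emph{Step 3: the square function.} As $X_{0}\rho \sim 1$, Hardy's inequality on $e$-lines, applied four times, gives
\[ \mathsf{S}^{2} \lesssim \int_{D} \rho^{9}|X_{0}^{4}\nabla^{2}u|^{2} \lesssim \int_{D} \rho^{9}|\nabla^{4}X_{0}^{2}u|^{2}. \]
For the second inequality, move the four factors $X_{0}$ to the right. At most two of them are lost to commutators. For every $\eta > 0$, harmonic functions $\tilde{u}$ on $B = B(0,1)$ satisfy
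\[ |\nabla^{4}X_{0}^{2}\tilde{u}(0)| \leq \eta\|\nabla^{2}\tilde{u}\|_{L^{2}(B)} + C_{\eta}\|X_{0}^{2}\tilde{u}\|_{L^{2}(B)}, \]
by \eqref{interior} and Arzel\`a--Ascoli. Rescaling this to Whitney balls of $D$ and choosing $\eta$ small, we get $\mathsf{S} \lesssim \|X_{0}^{2}u\|_{\rho}$.

\emph{Step 4: the maximal function.} Let $p'$ lie in the non-tangential region at $p \in \partial D$, and let $r := d(p,p')$. Let $\mathcal{M}$ be the Hardy--Littlewood maximal operator of $\mu$, and set $G(p) := \sup_{s > 0} (\rho|\nabla^{2}u|)(p \cdot se)$. By \eqref{interior}, $\|G\|_{L^{2}(\mu)} \lesssim \mathsf{S}$. By \eqref{interior} and \eqref{weighted}, there is a vector $\bar{v}$ such that
\[ |\nabla u(p') - \bar{v}| \lesssim \fint_{D \cap B(p,2r)} |\nabla u - \bar{v}| \lesssim \mathcal{M}G(p). \]
Let $\zeta \geq 0$ be a standard cut-off for $B(p,2r)$. Multiply \eqref{system} by $\zeta$ and integrate by parts:
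\[ \Big|\int_{\partial D} \zeta\Big(\mathrm{Id} - \sum_{k \geq 1} \ip{N}{e_{k}}A_{k}\Big)(\nabla u - \bar{v}) \, d\mu\Big| \lesssim \frac{1}{r}\int_{D \cap B(p,2r)} |\nabla u - \bar{v}| \lesssim r^{Q-1}\mathcal{M}G(p). \]
The matrix in brackets is $\mathrm{Id} + O(L)$. So $|\bar{v}|$, and hence $|\nabla u(p')|$, is $\lesssim \mathcal{M}(|\nabla u|)(p) + \mathcal{M}G(p)$. The maximal theorem and \eqref{green} now give
\[ \mathsf{A}^{2} \lesssim \int_{\partial D} |\nabla u|^{2} \, d\mu + \mathsf{S}^{2} \lesssim \mathsf{S}^{2} + \mathsf{R}. \]
Together with Step 3 and \eqref{coercive}, this shows that $\mathsf{A}^{2} + \mathsf{S}^{2} \lesssim \|g\|_{2}^{2} + \epsilon(\mathsf{A}^{2} + \mathsf{S}^{2})$. The last term can be absorbed for small $L$. Different apertures give comparable values of $\mathsf{A}$, so the required smallness depends only on $n$. \end{proof}

\begin{proof}[Proof of Theorem \ref{t:small}] Suppose first that the datum $g$ is a smooth function on $\W$. Let $u^{c}$ be the solution in $D = \{\varrho > c\}$ with this datum. By \eqref{trace}, the norms $\|\nabla u^{c}\|_{L^{2}(D)}$ stay bounded as $c \to 0$. Along a subsequence, $\mathbf{1}_{D}\nabla u^{c}$ converges weakly in $L^{2}(\Omega)$, and locally with all derivatives, to $\nabla u$ for some $u \in \mathcal{E}(\Omega)$. If $\phi \in \mathcal{E}(\Omega)$, integration along $e$-lines shows that the difference of its values on $\partial D$ and on $\Gamma$ tends to zero in $L^{2}(dq)$. So $u$ satisfies \eqref{weak}, and the estimate follows from Proposition \ref{p:apriori} and Fatou's lemma.

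A general datum is an $L^{2}$ limit of smooth data with a common compact support. By \eqref{trace}, the gradients of the solutions converge in $L^{2}(\Omega)$, and Fatou's lemma applies once more. \end{proof}

\end{document}
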